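\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}

\begin{document}
\title[Minimal spheres of unbounded index]{Minimal spheres of unbounded index for an open set of metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every three-manifold carries an open set of metrics with embedded
minimal spheres of unbounded Morse index. For a generic metric on a
closed orientable three-manifold, a stable minimal sphere forces
unbounded index in some fixed genus. For bumpy metrics of positive
scalar curvature on the three-sphere the converse also holds.
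\end{abstract}

\maketitle

\section{Introduction.}
With the spherical space form problem in view, Pitts and Rubinstein
\cite{PR} asked whether the genus of an embedded minimal surface in a
given three-manifold controls its Morse index. It does in a closed
manifold of positive Ricci curvature \cite{CS}. Hass, Norbury and
Rubinstein \cite{HNR} found a metric on every three-manifold with
embedded minimal spheres of unbounded index, but their construction
needs a circle symmetry and does not apply to generic metrics. Meeks
\cite[Conjecture 3.26]{Me1} conjectured that for a generic metric on a
closed three-manifold $M$, the index in the universal cover is bounded
in each genus if and only if $M$ has no stable minimal sphere.

We work without symmetry. We attach a long cylinder to a stable sphere
and apply minimax to a $k$-parameter family of surfaces in which
handles appear only at a cost in area. The surfaces of nearly maximal
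area then have genus bounded independently of $k$.

Unless we say otherwise, minimal surfaces are closed, connected and
embedded, and metrics carry the $C^\infty$ topology. Generic means
residual. A metric is {\em bumpy} if no closed immersed minimal surface
has a non-zero Jacobi field. This is a generic condition \cite{Wh2}.

\begin{thm} \label{th:open}
Every three-manifold $M$ carries an open set $\cU$ of metrics, each of
which has minimal spheres of unbounded Morse index. The set $\cU$ is
dense in the $C^0$ topology. It contains metrics of positive scalar
curvature if $M$ has one, and when $M=S^3$ its closure contains metrics
of non-negative Ricci curvature.
\end{thm}

\begin{thm} \label{th:generic}
A generic metric on a closed orientable three-manifold has the
following property. If $S$ is a stable minimal sphere, or a minimal
projective plane with stable double cover, then there are orientable
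minimal surfaces $\Sigma_j$ of one fixed genus, disjoint from $S$, with
$\dist(\Sigma_j,S)\to0$ and index tending to infinity.
\end{thm}

\begin{thm} \label{th:iff}
Let $g$ be a bumpy metric of positive scalar curvature on $S^3$. The
minimal surfaces of each fixed genus have bounded index if and only if
$g$ has no stable minimal sphere.
\end{thm}

By lifting the surfaces, Theorem~\ref{th:generic} proves the ``only
if'' half of Meeks's conjecture whenever $\pi_1(M)$ is finite.
Theorem~\ref{th:iff} proves both halves on $S^3$ in positive scalar
curvature. It also applies to the universal cover of any spherical
space form with a bumpy metric of positive scalar curvature. We do not
prove the ``if'' half without the curvature hypothesis, and the genus
in Theorem~\ref{th:generic} depends on the metric.

Individual metrics with unbounded index were found for tori by Colding
and Hingston \cite{CH}, and for every genus, also in positive scalar
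curvature, by Colding and De~Lellis \cite{CD2}, whose surfaces
accumulate on a stable sphere. The closest earlier work is that of Qiu
and Yin \cite{QY}. By gluing catenoidal necks they obtain an open set
of metrics on $\bbR P^3$ whose lifts have antipodally invariant minimal
spheres of unbounded index. Their stable sphere covers a projective
plane, which shows that the ``if'' half of the conjecture must be
stated on the cover. Song and Zhou \cite{SZ} showed that generically a
stable surface is approached by minimal surfaces of unbounded index,
but they do not bound the genus.

The cylinder is Song's device \cite{So}, and Wang and Zhou \cite{WZ}
have used it to find minimal spheres. Sweepouts by polynomials go back
to Gromov and Guth \cite{Gu}, and the countability argument for
Theorem~\ref{th:generic} is that of Irie, Marques and Neves \cite{IMN}.
The main new ingredient is the sweepout of Section~\ref{sec:sweep}. The
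``if'' half of Theorem~\ref{th:iff} is an application of the lamination
theory of Colding and Minicozzi and of Meeks, P\'erez and Ros, and may
be known to experts.

\section{The cylinder construction.}
In this section and the next two, $(N,g)$ is a compact connected
orientable three-manifold whose boundary consists of $q\geq1$ strictly
stable minimal spheres, and $a$ is the largest of their areas. We write
$|\Sigma|$ for area. We enlarge $N$ to closed manifolds $M_n$ without
creating new minimal surfaces of bounded area.

Push a boundary sphere into $N$ by $r$ times the first eigenfunction of
its Jacobi operator. These slices and their orthogonal trajectories
give collar coordinates $(x,r)\in S^2\times[0,\epsilon]$ in which
$g=u^2dr^2+h_r$. Write the area form of $h_r$ as $dA_r=e^wdA_0$. Then
$\partial_rw$ is $u$ times the mean curvature of the slice. So
$w=O(r^2)$, and by strict stability $\partial_rw>0$ for
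$0<r\leq\epsilon$ if $\epsilon$ is small.

Extend $w$ to $N$ and put $\hat g=e^{-w}g$, so that every slice has
area form $dA_0$. Continue $\hat g$ smoothly over $r\leq0$, keeping the
slices orthogonal to $\partial_r$ and of area form $dA_0$, so that it
is the product $dr^2+h_0$ for $r\leq-1$. To form $M_n$, stop at $r=-n$
and attach a ball on which $(x,r)$ continue as polar coordinates.
Continue $\hat g$ over this cap, in the same way for all $n$, so that
it has the form $dr^2+h_r$, is Euclidean near the centre, and has
$dA_r$ non-decreasing in $r$. For this it suffices to pass from a very
small round sphere to $h_0$ while scaling up rapidly. We call the
components of $\{r\leq0\}$ the {\em ends} of $M_n$.

Let $\chi$ be a smooth non-decreasing function equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\theta_n(r)$ be smooth,
of $C^1$ norm at most $1/n$, zero for $r\geq1/n$, constant on a small
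Euclidean ball about the centre of the cap, and with $\theta_n'>0$ in
between. Put
\[ g_n=e^{w_n}\hat g,\qquad w_n=\chi(nr)w+\theta_n(r), \]
with $w_n=w$ outside the collars and ends. Then $g_n\leq g$ on $N$,
with equality outside $\{r<1/n\}$, and
$e^{-1/n}\hat g\leq g_n\leq\hat g$ on the ends. Every slice with
$r\leq\epsilon$ is strictly mean convex for $g_n$. The functions $w_n$
converge in $C^1$ to the function $w_\infty$ equal to $w$ on $N$ and to
$0$ on the ends.

\begin{lemma} \label{th:confine}
Let $\varphi:N\to[0,1]$ be smooth and equal to $1$ near $\partial N$,
and extend it by $1$ over the ends. Given $A$, if $n$ is large enough
then for all $t\in[0,1]$ every minimal surface of area at most $A$ in
$(M_n,(1+t\varphi)g_n)$ misses $\{r\leq1/n\}$.
\end{lemma}
\begin{proof}
Suppose that $\Sigma_n$, with parameters $t_n\to t$, are
counterexamples. Choose $0<\epsilon'\leq\epsilon$ with $\varphi=1$ on
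$\{r\leq\epsilon'\}$. By the maximum principle $\Sigma_n$ is not
contained in $\{r<\epsilon'\}$. The conformal factors are bounded in
$C^1$, so the $\Sigma_n$ have bounded mean curvature for $\hat g$. By
the monotonicity formula they have bounded diameter. By Allard's
compactness theorem \cite{Al} a subsequence converges to an integral
varifold $V$, which is stationary for
$(1+t\varphi)e^{w_\infty}\hat g$. Its support is the Hausdorff limit of
the $\Sigma_n$. So it is connected, meets some end, and is not
contained in $\{r<\epsilon'\}$.

Let $r_0\leq0$ be the least value of $r$ on $\spt V$ in that end, and
let $S$ be the slice $r=r_0$. Near $S$ the limit metric agrees to first
order along $\spt V$ with a smooth metric for which $S$ is minimal,
namely $(1+t)\hat g$ if $r_0<0$ and an extension of $(1+t)g$ if
$r_0=0$. By the strong maximum principle of Solomon and White
\cite{SW}, $\spt V$ contains $S$. Subtracting $S$ leaves a stationary
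integral varifold, and after finitely many repetitions the support of
the remainder misses $S$. Thus $S$ is a component of $\spt V$, which is
a contradiction.
\end{proof}

\begin{lemma} \label{th:bisect}
Given $k$, if $n$ is large enough there are disjoint regions
$U_1,\ldots,U_k$ in an end of $M_n$ with the following property.
Suppose that an open set $\Omega$ contains half of the $\hat g$-volume
of each $U_j$, and that its boundary lies in a surface $Z$ with
finitely many singular points. Then $Z\cap\bigcup U_j$ has $g_n$-area
at least $(k-\frac1{10})a$.
\end{lemma}
\begin{proof}
In an end whose slices have area $a$, divide the product region into
$k$ cylinders of length $l=(n-1)/k$. Work in one of them with the
metric $\hat g$, and suppose that $Z$ has area at most $a$ there. Let
$\alpha(r)$ be the area of the slice of $\Omega$. The isoperimetric
inequality on $(S^2,h_0)$ and the coarea formula give
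$\int\min(\alpha,a-\alpha)\,dr\leq ca$, with $c$ depending only on
$h_0$. Since $\alpha$ has mean $a/2$, for large $l$ each of the sets
$\{\alpha\leq a/2\}$ and $\{\alpha\geq a/2\}$ has length at least
$l/4$. So there are slices with $\alpha\leq4ca/l$ and with
$\alpha\geq a-4ca/l$. The projection of $Z$ to $S^2$ therefore has area
at least $a-8ca/l$. Add over the $k$ cylinders and use
$g_n\geq e^{-1/n}\hat g$.
\end{proof}

\section{A sweepout with few handles.} \label{sec:sweep}
A {\em Simon--Smith family} in a closed orientable three-manifold is a
family of closed sets $Z_P$, indexed by a finite cubical complex, with
the following properties. Apart from a finite singular set, of size
bounded independently of $P$, each $Z_P$ is a smooth embedded surface
separating the manifold into two open sets. The area is continuous in
$P$. As $P\to P_0$, the set $Z_P$ enters every neighbourhood of
$Z_{P_0}$ and converges to it smoothly away from its singular set. The
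genus of $Z_P$ is the largest total genus of a compact subsurface of
its smooth part.

Put $\delta_0=10^{-3}$. We call $N$ a {\em shallow ball} if $a\geq2$,
the collar coordinates extend to polar coordinates $(x,r)$ on $N$, and
\begin{equation} \label{eq:shallow}
\begin{aligned}
&dA_r\leq dA_0 &&\text{for } r\geq\delta_0,\\
&dA_r\leq1.01\,dA_0,\quad g\leq2(dr^2+g_{S^2})
&&\text{for } 0\leq r\leq\delta_0.
\end{aligned}
\end{equation}

Fix $k$ and $n$, and let $\cP$ be the unit sphere in the space of real
polynomials in one variable of degree at most $k$. We construct smooth
functions $F_P$ on $(M_n,g_n)$, for $P\in\cP$, whose zero sets $Z_P$
have these properties:
\begin{enumerate}
\item[(i)] $F_P$ is continuous in $P$, and $F_{-P}=-F_P$.
\item[(ii)] The $Z_P$ form a Simon--Smith family.
\item[(iii)] $|Z_P|\leq ka+C$.
\item[(iv)] If $|Z_P|\geq(k-\frac12)a$ then $Z_P$ has genus at most
$\gamma$.
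\item[(v)] The constants $C$ and $\gamma$ are independent of $k$ and
$n$, and can be kept fixed under small changes of $(N,g)$.
\item[(vi)] If $N$ is a shallow ball we can take $C=a/10$ and
$\gamma=0$.
\end{enumerate}
Property (i) will be clear from the definition, and (ii) is
Lemma~\ref{th:position}. Lemmas~\ref{th:area} and \ref{th:genus} give
the rest. The idea is to assign an interval of the line to each of many
slices of $M_n$, and to let the number of sign changes of $P$ in that
interval decide how complicated $F_P$ may be on the slice. Where the
roots of $P$ are spread out, $Z_P$ meets the slices in nearly round
circles and has no handles. Where they crowd together, sheets of $Z_P$
are lost.

Cut each end along slices into {\em slabs} of coordinate thickness at
most $\delta$ and a ball of radius $\delta$ about the centre of the
cap. The {\em nodes} are these small balls, the slices between
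consecutive slabs, and $N$ itself, which we call the {\em core}. Each
slab joins two nodes. The nodes of one end, without the core, form a
{\em chain}. To prove (vi) we cut $N$ into slabs and a small ball as
well, keeping the shell $0\leq r\leq\delta_0$ as a single slab. In that
case there is no core, and there is a single chain joining two small
balls.

We give each three-dimensional block an algebraic model. A slab is
modelled on $S^2\times[0,1]$, with coordinates $(x,b)$, and a small
ball on the unit ball of $\bbR^3$. Recall that a {\em Nash} function or
chart is one that is analytic and semialgebraic. The manifold obtained
from $N$ by filling its collars with balls is diffeomorphic to a
non-singular real algebraic set \cite[Chapter 14]{BCR}. By the disc
theorem we may assume that these balls, with their polar coordinates,
are round balls in Nash charts. This gives a model for the core.

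Identify each block with its model by a smooth homeomorphism that is a
diffeomorphism on the interior, and near the boundary has the form
$(x,r)\mapsto(x,\beta(r))$ with all derivatives of $\beta$ vanishing at
the boundary. A continuous function that is smooth on each model is
then smooth on $M_n$. By Hardt's triviality theorem
\cite[\S9.3]{BCR}, if $G$ ranges over a finite-dimensional space of
Nash functions on a model, the Betti numbers of $\{G\geq0\}$ are
uniformly bounded. So is the number of isolated zeros of $G$ on the
members of a semialgebraic family of curves.

Choose polynomials $e^v_0=1,e^v_1,e^v_2,\ldots$ on each node $v$. Along
a chain we alternate between the two lists
\[ 1,\ x_1,\ x_2,\ x_3,\ x_1^2,\ x_1^3,\ldots\qquad\text{and}\qquad
   1,\ x_3,\ x_2,\ x_1,\ x_1^2,\ x_1^3,\ldots \]
On the core we list the monomials, in order of degree, in three ambient
coordinates that form a chart at some point. There the degree of
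$e^v_i$ is $O(i^{1/3})$. On every node a non-trivial combination of the
$e_i^v$ is analytic and is non-zero almost everywhere.

Assign disjoint open intervals $I_v\subset\bbR$ to the nodes, those of
each chain being consecutive and in the order of the chain. Let
$m_v=m_v(P)$ be the number of sign changes of $P$ in $I_v$.

\begin{lemma} \label{th:coeff}
For each $v$ there is a continuous odd map $(c^v_0,\ldots,c^v_k)$ from
$\cP$ to the unit sphere of $\bbR^{k+1}$ such that $c^v_i(P)=0$ for
$i>m_v(P)$ and $c_i^v(P)\neq0$ for $i=m_v(P)$. If $m_v(P)=0$ then
$c^v_0(P)$ is the sign of $P$ on $I_v$.
\end{lemma}
\begin{proof}
The set $Y_i=\{m_v\leq i\}$ is closed. Let $\sigma(P)$ be the sign of
$P$ just to the right of the left endpoint of $I_v$. It is locally
constant on $Y_i\setminus Y_{i-1}$, since $i+1$ points at which $P$
alternates in sign have the same signs for nearby polynomials. Define
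$c_0=\sigma$ on $Y_0$, and $c_i=\sigma\dist(\cdot,Y_{i-1})$ on $Y_i$
for $i\geq1$. These functions are continuous and odd. Extend them
continuously to $\cP$, take odd parts, and normalise the resulting
vector.
\end{proof}

Put $p_v=\sum_ic^v_i(P)e^v_i$. Let $F^0_P$ equal $p_v$ on the node $v$,
and equal $(1-b)p_v(x)+bp_{v'}(x)$ on the slab from $v$ to $v'$. To put
its zero set in general position we define
\[ F_P=F^0_P+\sum_{v}\sum_{i=0}^kc^v_i(P)\,\xi^v_i. \]
Here $\xi^v_i$ is a polynomial $\eta$ on the node $v$. On each adjacent
slab, with $b=0$ at $v$, it is $(1-b)\eta(x)+b(1-b)\eta'(x,b)$ for
another polynomial $\eta'$, and elsewhere it is zero. We require $\eta$
and $\eta'$ to have degree at most $4i+5$. So on each block $F_P$ lies
in a finite-dimensional space of Nash functions determined by the
numbers $m_v$ of the one or two nodes involved.

\begin{lemma} \label{th:position}
For almost every choice of $\xi=(\xi^v_i)$, the $Z_P$ form a
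Simon--Smith family.
\end{lemma}
\begin{proof}
Let $Q$ be the interior of a block, or a sphere between two blocks, and
let $e$ be its dimension. The restriction $F_P|_Q$ involves at most two
nodes. Let $m$ be the larger of their numbers of sign changes, attained
at $v$ say. Then $F_P|_Q$ depends on at most $2m+2$ coefficients, and
$c^v_m\neq0$.

Put $s=2m+3$. Polynomials of degree at most $2s-1=4m+5$ realise
arbitrary $1$-jets at $s$ distinct points. By varying $\xi^v_m$ we see
that the requirement of a singular zero at each of $s$ distinct points
of $Q$ imposes $(e+1)s$ independent conditions. The points and the
coefficients supply fewer than $(e+1)s$ parameters. So the set of $\xi$
for which this ever happens has measure zero. A singular zero of $F_P$
is a singular zero of its restriction to some $Q$, so there are
boundedly many.

Smooth convergence away from the singular points follows from the
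implicit function theorem. Almost every coordinate segment meets $Z_P$
in boundedly many points, so the area of $Z_P$ in a ball of radius
$\rho$ is $O(\rho^2)$, uniformly in $P$. Hence the area is continuous.
\end{proof}

The {\em excess} of a slab joining two nodes $v,v'$ of a chain is
$(m_v+m_{v'}-3)_+$.

\begin{lemma} \label{th:count}
Let $J$ be the number of sign changes of $P$ on the convex hull of the
intervals of a chain. Suppose that no $p_v$ of the chain vanishes at
$x\in S^2$, and let $\nu(x)$ be the number of its slabs with
$p_v(x)p_{v'}(x)<0$. Then $J-\nu(x)$ is at least the total excess of
any set of slabs of the chain no two of which share a node.
\end{lemma}
\begin{proof}
If $m_v=0$ then $p_v$ is the sign of $P$ on $I_v$, and otherwise $P$
takes both signs on $I_v$. So there are points $t_v\in I_v$ at which
$P$ has the sign of $p_v(x)$. For each slab of positive excess in the
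given set, mark two further points, just inside the two ends of the
convex hull of $I_v\cup I_{v'}$. Along all the chosen points $P$
changes sign at least $\nu(x)$ times. Within such a hull the four
chosen points see at most three sign changes, while $P$ has at least
$m_v+m_{v'}$.
\end{proof}

When there is a core, let $\Lambda(P)$ be $m_N$ plus half of the total
excess of all slabs. For a shallow ball, let $m(P)$ be the largest
value of $m_v+m_{v'}$ over the slabs.

\begin{lemma} \label{th:area}
If first $\delta$ and then $\xi$ are chosen small enough, then
\begin{equation} \label{eq:general}
|Z_P|\leq ka+C-\tfrac12a\Lambda(P),
\end{equation}
with $C$ as in {\rm(v)}. For a shallow ball,
\begin{equation} \label{eq:ball}
|Z_P|\leq a\Bigl(k-(m(P)-3)_++\frac{m(P)+2}{100}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Consider a slab, and let $dA$ be an area form on $S^2$ that dominates
the area forms of its slices. We can take $dA=dA_0$, except that in the
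shell we take $1.01\,dA_0$. If $\#(x)$ is the number of zeros of $F_P$
above $x$, the area of $Z_P$ in the slab is at most
\begin{equation} \label{eq:split}
\int_{S^2}\#(x)\,dA+\sup|\partial_r|\int
{\rm length}(Z_P\cap\{r=s\})\,ds.
\end{equation}
If $m_v=m_{v'}=0$ and $p_v=p_{v'}$ there are no zeros in the slab, so
at most $3k+q$ slabs meet $Z_P$. For almost every $s$ the length is
bounded independently of $P$, $\xi$ and $\delta$. So as $\delta\to0$
the sum of the second terms of (\ref{eq:split}), over all slabs but the
shell, tends to zero. So does the area in the small balls. Fix $\delta$
so that these total less than $a/200$.

The remaining quantities are bounded by averages of the number of zeros
of $F_P$ over families of Nash curves, on almost none of which $F^0_P$
vanishes identically. The number of zeros on almost every curve is
uniformly bounded. By Rolle's theorem, as $\xi\to0$ its upper limit is
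at most the number of zeros of $F^0_P$ counted with multiplicity. So by
Fatou's lemma we may use the latter number, with an error that tends to
zero with $\xi$. The error is uniform in $P$, as one sees by taking a
convergent sequence $P_j$ along which every $m_v$ is constant. There
are three families to consider.

On the segment of a slab above $x$, the function $F^0_P$ is affine in
$b$. For a slab next to the core, the first term of (\ref{eq:split}) is
therefore at most $a$ in the limit. For a slab of a chain it is at most
the $dA$-measure of $\{p_vp_{v'}<0\}$, which is continuous in $P$. By
Lemma~\ref{th:count}, applied to alternate slabs, the chains contribute
at most $a(k-\Lambda)$ in total when there is a core. For a shallow
ball the chain contributes at most $a(k-(m-3)_+)+a/100$, the last term
coming from the shell.

In the shell, $F^0_P$ has degree at most $m$ on each slice, so it has
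at most $2m$ zeros on almost every great circle. By Crofton's formula
and (\ref{eq:shallow}), the second term of (\ref{eq:split}) is at most
$4\pi m\delta_0\leq am/100$ in the limit. This proves (\ref{eq:ball}).

Cover the model of the core by finitely many Nash cubes, which near the
boundary are products in $(x,r)$. Their coordinate segments lie on
algebraic curves of bounded degree. By B\'ezout's theorem $F^0_P$ has
$O((1+m_N)^{1/3})$ zeros, with multiplicity, on almost every segment.
So the area in the core is at most $C_1(1+m_N)^{1/3}$, where $C_1$
depends only on the model and on an upper bound for $g$ in these
charts. Altogether
\[ |Z_P|\leq a(k-\Lambda)+C_1(1+m_N)^{1/3}+(q+1)a, \]
and (\ref{eq:general}) follows since $m_N\leq\Lambda$. The collar
coordinates vary continuously with $(N,g)$, so the same model and the
same $C$ serve for nearby metrics.
\end{proof}

\begin{lemma} \label{th:genus}
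If $\xi$ is small enough, the genus of $Z_P$ is bounded in terms of
$\Lambda(P)$ and the model of the core alone. For a shallow ball it is
zero when $m(P)\leq3$.
\end{lemma}
\begin{proof}
A compact subsurface of the smooth part of $Z_P$ embeds in
$\{F_P=c\}$ for every small regular value $c$. Put $G=F_P-c$ and
$\Omega=\{G\geq0\}$. The total genus of $\partial\Omega$ is at most
$b_1(\Omega)$. The blocks are arranged in a tree, so the
Mayer--Vietoris sequence gives
\begin{equation} \label{eq:mv}
b_1(\Omega)\leq\sum_{\text{blocks }Q}b_1(\Omega\cap Q)
+\sum_{T}\bigl(b_0(\Omega\cap T)-1\bigr)_+,
\end{equation}
where $T$ runs over the spheres between blocks.

Suppose that a function on the unit ball or unit sphere is $C^2$-close
to a non-zero affine function. Then the set where it is non-negative is
empty, or is connected with $b_1=0$. This is clear if the affine
function is constant. Otherwise a change of coordinates $C^2$-close to
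the identity makes the function affine and leaves the ball strictly
convex. Since $p_v$ is affine when $m_v\leq3$, a node of a chain with
$m_v\leq3$ contributes nothing to (\ref{eq:mv}).

Now take a slab of excess zero. Because the two lists are in opposite
orders, $p_v$ and $p_{v'}$ can be proportional only if both are
constant. If they are $1$ and $-1$, then $\partial_bG\neq0$ and
$\Omega$ meets the slab in a copy of $S^2\times[0,1]$. In all other
cases $(1-b)p_v+bp_{v'}$ is a non-zero affine function for every $b$.
The projection of this part of $\Omega$ to the $b$-axis then has
connected fibres with $b_1=0$, and so $b_1=0$ for this part by the
Vietoris--Begle theorem. Both arguments apply to all functions in a
$C^2$-neighbourhood, and the pairs $(p_v,p_{v'})$ in question form a
compact set. So one bound on $\xi$ and $c$ serves for all $P$. This
proves the statement for a shallow ball.

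In general at most $2\Lambda$ slabs have positive excess, at most
$4\Lambda$ nodes of chains have $m_v>3$, and every node has
$m_v\leq2\Lambda+3$. Apart from these slabs and nodes, only the core
and the $q$ slabs next to it contribute to (\ref{eq:mv}). Each
contribution is bounded in terms of $\Lambda$ by Hardt's theorem.
\end{proof}

If $|Z_P|\geq(k-\frac12)a$, then $\Lambda(P)\leq1+2C/a$ by
(\ref{eq:general}), and for a shallow ball $m(P)\leq3$ by
(\ref{eq:ball}). This completes the proof of (i)--(vi).

\section{Minimax.}
Take a Simon--Smith family of genus at most $\gamma$ indexed by $X$,
and a subcomplex $X_0\subset X$. Its {\em width} $W$ is the infimum of
$\max_P|\psi_P(Z_P)|$ over continuous families of diffeomorphisms
$\psi_P$ homotopic to the identity relative to $X_0$. We use the
minimax theorem in the following form.
\begin{quote}
If $W$ is positive and greater than $\max_{X_0}|Z_P|$, then there are
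disjoint minimal surfaces $\Gamma_i$ and positive integers $n_i$ with
$W=\sum n_i|\Gamma_i|$. A two-sided $\Gamma_i$ has genus at most
$\gamma$, and is stable if $n_i>1$. A one-sided $\Gamma_i$ has a stable
double cover.
\end{quote}
Existence and the genus bound come from the theory of Simon and Smith
\cite{CD1,Ke}. The assertions about stability are the multiplicity one
theorem of Wang and Zhou \cite[\S7]{WZ}, where the relative setting is
also treated. For families with finitely many singular points see
\cite{CL,CLW}.

\begin{prop} \label{th:minimax}
Let $C$ and $\gamma$ be as in Section~\ref{sec:sweep}, let $\varphi$ be
as in Lemma~\ref{th:confine}, and let $k\geq1$. There is a continuous
function $W$ on $[0,1]$ with
\[ (1+t)(k-\tfrac1{10})a\leq W(t)\leq(1+t)(ka+C) \]
such that $W(t)=\sum n_i|\Gamma_i|$, where the $\Gamma_i$ are disjoint
minimal surfaces for $(1+t\varphi)g$ in the interior of $N$ that
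satisfy the conclusions of the minimax theorem.
\end{prop}
\begin{proof}
Choose $n$ large enough for Lemma~\ref{th:confine}, with $A=2(ka+C)$,
and for Lemma~\ref{th:bisect}. Divide $\cP/\pm$ into cubes so small
that the $g_n$-area $|Z_P|$ varies by less than $a/6$ on each. Let $X$
be the union of the closed cells that meet
$\{|Z_P|\geq(k-\frac13)a\}$, and let $X_0$ be the union of the cells of
$X$ that do not. Then $X_0$ contains the frontier of $X$, and by (iv)
the family has genus at most $\gamma$ on $X$. Let $W(t)$ be its width
for $(1+t\varphi)g_n$. This is continuous in $t$, and the upper bound
follows from (iii).

Extend an admissible $\psi$ by the identity to $\cP/\pm$. The sets
$\psi_P(\{F_P>0\})$ vary continuously in $L^1$, and up to null sets
$P$ and $-P$ give complementary sets. By the Borsuk--Ulam theorem one
of them bisects all of $U_1,\ldots,U_k$. Since $\varphi=1$ on the ends,
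Lemma~\ref{th:bisect} shows that the corresponding surface has area at
least $(1+t)(k-\frac1{10})a$. On $X_0$ and outside $X$ the areas are at
most $(1+t)(k-\frac13)a$. So this $P$ lies in $X$, which gives the
lower bound, and the minimax theorem applies. By
Lemma~\ref{th:confine} the $\Gamma_i$ lie where $g_n=g$.
\end{proof}

\section{Metrics with a stable sphere.}
We use two results of Chodosh, Ketover and Maximo
\cite[Theorems 1.3 and 1.17]{CKM} on minimal surfaces of bounded index
in a closed three-manifold. If the scalar curvature is positive, their
areas are bounded. In general, a subsequence converges smoothly away
from finitely many points to a smooth minimal lamination of the whole
manifold. Recall also that in positive scalar curvature an orientable
two-sided stable minimal surface is a sphere, with bounded area and, by
\cite{Sc}, bounded curvature.

\begin{lemma} \label{th:ball}
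Let $N$ be a ball with strictly stable boundary in a closed
three-manifold of positive scalar curvature, and suppose that its
interior contains no stable minimal sphere. Then for every $k\geq1$ it
contains a minimal surface $\Sigma_k$ of genus at most $\gamma$ with
$(k-\frac1{10})a\leq|\Sigma_k|\leq ka+C$. The index of $\Sigma_k$ tends
to infinity.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{th:minimax} with $t=0$. Closed surfaces in a
ball are two-sided, so each $\Gamma_i$ is unstable and $n_i=1$. Suppose
that there are two of them, $\Gamma_1$ and $\Gamma_2$. The part of $N$
between them has minimal boundary, so we can minimise area there in the
$\bbZ_2$-homology class of $\Gamma_1$. The minimiser is a union of
stable minimal surfaces, so it is empty or is $\partial N$. Neither is
homologous to $\Gamma_1$, as an arc from $\Gamma_1$ to $\Gamma_2$
shows. Thus there is just one $\Gamma_i$, which we take as $\Sigma_k$.
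The areas tend to infinity, and hence so do the indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:open}]
Consider a smooth metric $ds^2+f(s)^2g_{S^2}$, $0\leq s\leq R$, on a
ball $B$. Its scalar curvature is $2(1-f'^2)/f^2-4f''/f$. A slice is
minimal when $f'=0$, and is then strictly stable if $f''>0$ and
unstable if $f''<0$. Call the metric a {\em model ball} if
\begin{enumerate}
\item[(a)] $f'$ has just one zero in $(0,R)$, at which $f''<0$, and
$f'(R)=0<f''(R)$;
\item[(b)] the scalar curvature is positive;
\item[(c)] $f(R)=1$, $f\leq1+\delta_0$, and $f<1$ on $[0,R-\delta_0]$.
\end{enumerate}
A model ball extends to a metric of positive scalar curvature on $S^3$:
let $f''$ become negative just after $R$, and close up with a concave
profile. Its only stable minimal sphere is $\partial B$. Indeed, the
normal component of a rotation field on such a sphere is a Jacobi field
of mean zero, which vanishes by stability, so the sphere is a slice.

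Let $g$ be a metric on $B$, close to a model ball, for which
$\partial B$ is minimal. The collar coordinates of $g$ are close to
$(x,R-s)$, so $(B,g)$ is a shallow ball by (c). It also extends to a
metric of positive scalar curvature on $S^3$. If $g$ is close enough,
there is no stable minimal sphere in the interior. Otherwise a sequence
of these would converge smoothly to $\partial B$, and so would lie in
collars foliated by mean convex slices. By Lemma~\ref{th:ball} and
(vi), for every $k$ there is a minimal sphere in $(B,g)$ with area
within $a/10$ of $ka$, and the indices tend to infinity.

Let $\cU$ be the set of metrics on $M$ that, after scaling, contain
such a ball $(B,g)$. It is open, because a strictly stable sphere
persists under perturbation.

To see that $\cU$ is $C^0$-dense, take $\kappa$ and $\tau$ small and
let $f=\kappa^{-1}\sin\kappa s$ on $[0,1]$. On $[1,1+\tau]$ keep
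$f''<0$ and bring $f'$ down to a very small negative value. Then let
$f''$ become positive but less than $1/4$, so that $f'$ returns to zero
at some $R\leq1+2\tau$ with $f(R)>f(1-\tau)$. After scaling by $f(R)$
this is a model ball. Continue $f$ so that it stays close to $s$ and
equals $s$ for $s\geq2$. The resulting metric on $\bbR^3$ is as close
as we like to the Euclidean one in $C^0$. A small copy of it can be
inserted into any metric on $M$ by a $C^0$-small change.

If $M$ has a metric of positive scalar curvature, take the connected
sum \cite{GL} with the extension of a model ball to $S^3$, at a point
outside $B$.

Finally, let $f_0$ be a concave profile for a metric on $S^3$ that is
round near the poles, with $f_0=1$ on an interval. This metric has
non-negative Ricci curvature and positive scalar curvature. Let $\zeta$
vanish near the poles and be non-decreasing before that interval. On
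the interval let $\zeta'$ be positive up to a non-degenerate maximum,
followed within distance $\delta_0/4$ by a non-degenerate minimum at
$R$ with $\zeta(R)>\zeta(R-\delta_0/2)$. For small $\tau>0$ the profile
$f_0+\tau\zeta$ on $[0,R]$ is a model ball after scaling. So $f_0$
gives a metric in the closure of $\cU$.
\end{proof}

Now let $M$ be closed and orientable. Let $S$ be a strictly stable
minimal sphere, or a minimal projective plane with strictly stable
double cover.

\begin{lemma} \label{th:index}
If the minimal surfaces $\Sigma_j$ are disjoint from $S$ and
$\dist(\Sigma_j,S)\to0$, then their indices tend to infinity.
\end{lemma}
\begin{proof}
Otherwise a subsequence converges, away from finitely many points, to a
smooth lamination. The union of its leaves is the Hausdorff limit of
the $\Sigma_j$, so it is connected and meets $S$. No leaf crosses $S$,
so $S$ is a leaf by the maximum principle. Since $\pi_1(S)$ is finite,
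a leaf that passes close enough to $S$ is compact and lies in the mean
convex collar of $S$. This collar contains no minimal surface other
than $S$. Thus $S$ is isolated in the lamination, and so is the whole
limit. But then $\Sigma_j$ lies in the collar for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:generic}]
The surface $S$ continues to a surface $S_g$ of the same kind for all
$g$ in an open set $\cO$ of metrics. Let $N$ be a component of $M$ cut
open along $S_g$. By (v) we may shrink $\cO$ so that one $\gamma$
serves throughout. Countably many such sets $\cO$ account for all pairs
$(g,S)$.

Let $\cO_j$ be the set of $g\in\cO$ that have a non-degenerate minimal
surface $\Sigma$ with $0<\dist(\Sigma,S_g)<1/j$, which is either
two-sided of genus at most $\gamma$, or one-sided with strictly stable
double cover. This set is open. To see that it is dense in $\cO$, take
a bumpy $g\in\cO$. Let $\varphi:M\to[0,1]$ equal $1$ near $S_g$ and be
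supported within distance $1/(2j)$ of it, and let $\tau>0$ be small.
Choose $k$ with
\[ (1+\tau)(k-\tfrac1{10})a>ka+C. \]
The function $W$ of Proposition~\ref{th:minimax} then takes uncountably
many values on $[0,\tau]$. A minimal surface for $(1+t\varphi)g$ that
misses the support of $\varphi$ is minimal for $g$, and $g$ has only
countably many minimal surfaces. So for some $t\in[0,\tau]$ one of the
$\Gamma_i$ meets the support of $\varphi$.

As in \cite{IMN}, multiply the metric near $\Gamma_i$ by
$\exp(\tau'\dist(\cdot,\Gamma_i)^2)$, cut off away from $S_g$. This
keeps $\Gamma_i$ minimal and raises all its Jacobi eigenvalues, and
those of its double cover, by a multiple of $\tau'$. For small
$\tau'>0$ the new metric lies in $\cO_j$, and it can be made as close
to $g$ as we like.

So a generic metric is bumpy and lies in every $\cO_j$ whenever it lies
in $\cO$. For a bumpy metric, stability of $S$ or of its double cover
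is strict. We obtain surfaces $\Sigma_j$ whose indices tend to infinity
by Lemma~\ref{th:index}. In particular they are eventually two-sided,
and a subsequence has constant genus.
\end{proof}

\section{Metrics without a stable sphere.}
One half of Theorem~\ref{th:iff} is now immediate. A bumpy metric of
positive scalar curvature on $S^3$ has finitely many stable minimal
spheres, since they form a compact set. If there are any, apply
Lemma~\ref{th:ball} to a ball of least volume bounded by one of them.

For the other half, let $M=S^3$ have positive scalar curvature and no
stable minimal sphere. The metric need not be bumpy. Ejiri and Micallef
\cite{EM} bound the index in terms of area and genus. So we suppose
that $\Sigma_i$ are minimal surfaces of genus at most $\gamma$ with
$|\Sigma_i|\to\infty$, and derive a contradiction.

Call a leaf of a minimal lamination stable if its two-sided cover is
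stable. Limit leaves are stable \cite{MPR1}. In a limit of embedded
minimal surfaces, any other leaf is approximated by finitely many
ordered graphs. So it is stable if the surfaces are stable, or if the
number of graphs is unbounded. A lamination with stable leaves extends
across a finite set \cite[\S7]{MPR2}, and a complete two-sided stable
surface in $M$ is a compact sphere \cite{SY}. Hence:
\begin{itemize}
\item[($*$)] the complement of a finite subset of $M$ has no non-empty
minimal lamination with stable leaves.
\end{itemize}

\begin{lemma} \label{th:discs}
After passing to a subsequence there is a finite set $E$ such that
every point outside $E$ is the centre of a ball meeting $\Sigma_i$ only
in discs for all large $i$.
\end{lemma}
\begin{proof}
Call $p$ a {\em neck point} if there are closed balls $B_i(p)$ about
$p$, transverse to $\Sigma_i$ and with radii tending to zero, such that
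$H_1(\Sigma_i\cap B_i(p);\bbZ_2)\neq0$. It is enough to show that no
subsequence has $\gamma+1$ neck points, for we can then take a
subsequence with as many as possible and let $E$ be the set of them.

Suppose that there are $\gamma+1$. For each of them choose a simple
closed curve representing a non-zero class in
$H_1(\Sigma_i\cap B_i(p);\bbZ_2)$. Some non-empty subfamily of these
curves bounds a subsurface of $\Sigma_i$. On each of the two sides of
$\Sigma_i$ take an integral current of least area with the same
boundary as this subsurface. Away from the curves, these are embedded
two-sided stable minimal surfaces.

Fix small disjoint convex balls about the neck points. If both currents
lay in these balls, they would lie in the $B_i(p)$ by the maximum
principle. Each curve of the subfamily would then bound on both sides
of $\Sigma_i$ within $B_i(p)$, and so would bound in
$\Sigma_i\cap B_i(p)$ by the Mayer--Vietoris sequence. This is not the
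case, so one of the currents leaves the fixed balls. By the curvature
estimate \cite{Sc}, these stable surfaces subconverge away from the
neck points to a lamination that contradicts ($*$).
\end{proof}

After passing to a further subsequence there is a relatively closed set
$K\subset M\setminus E$ such that the curvature of $\Sigma_i$ blows up
at each point of $K$, while $\Sigma_i$ converges to a minimal
lamination $\cL$ of $M\setminus(E\cup K)$.

We use the theorem of Colding and Minicozzi \cite[Theorem 0.1]{CM},
with Meeks's description of the singular set \cite{Me2}; for the
Riemannian setting see \cite{MR,BT}. Let $T_j$ be properly embedded
minimal discs in balls exhausting $\bbR^3$, for metrics converging
smoothly to the Euclidean one, whose curvature blows up at a point.
Then along a subsequence there is a line $\ell$ through that point,
away from which $T_j$ has locally bounded curvature and converges to
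the foliation by planes orthogonal to $\ell$. Away from $\ell$, the
disc $T_j$ consists of two multi-valued graphs that spiral around
$\ell$.

\begin{lemma} \label{th:blowup}
Let $z_j\in K$ converge to a point of $K$, and let $\rho_j\to0$.
Rescale $M$ about $z_j$ by $1/\rho_j$. Along a subsequence $K$
converges to a subset $K_\infty$ of a line $\ell$ through the origin.
Every disc outside $K_\infty$ that is a smooth limit of discs in leaves
of $\cL$ lies in a plane orthogonal to $\ell$ and misses $\ell$.
\end{lemma}
\begin{proof}
Choose $i(j)$ so large that the rescaled $\Sigma_{i(j)}$ have curvature
blowing up at every point of $K_\infty$, and approximate the rescaled
$\cL$ on larger and larger compact sets outside $K$. By
Lemma~\ref{th:discs} and the convex hull property they meet large balls
in discs. Apply the theorem to a disc $T_j$ whose curvature blows up at
the origin.

A smooth limit of discs in $\Sigma_{i(j)}$ lies in a plane orthogonal
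to $\ell$, since $\Sigma_{i(j)}$ is embedded. It misses $\ell$, since
otherwise these discs would cut the spirals of $T_j$. This proves the
last statement. A point of $K_\infty$ off $\ell$ would give a second
sequence of discs, converging to a foliation by planes away from a line
$\ell'\neq\ell$. Pieces of these planes would contradict what we have
just shown.
\end{proof}

\begin{lemma} \label{th:leaf}
The lamination $\cL$ has a stable leaf.
\end{lemma}
\begin{proof}
A subsequence of $\Sigma_i/|\Sigma_i|$ converges to a non-zero
stationary varifold $V$. A point of $\spt V$ outside $E\cup K$ lies on
a limit leaf or on a leaf of unbounded multiplicity, which is stable.
So suppose that $\spt V\subset E\cup K$.

By the maximum principle \cite{Wh1}, a function whose Hessian has
positive trace on every $2$-plane has no local maximum on $\spt V$. So
$\spt V$ is not finite, and it contains a point $z\in K$. By
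Lemma~\ref{th:blowup} there is a small sphere about $z$ that meets $K$
only near the $y_3$-axis of suitable normal coordinates. The function
$2y_1^2+2y_2^2-y_3^2$ is zero at $z$ and negative where $\spt V$ meets
this sphere, which contradicts the maximum principle.
\end{proof}

\begin{lemma} \label{th:complete}
A stable leaf $L$ extends smoothly across punctures lying in $K$ to a
surface on which every divergent path of finite length tends to a point
of $E$.
\end{lemma}
\begin{proof}
Let $d$ be the distance to $E\cup K$. By \cite{Sc} the norm of the
second fundamental form of $L$ is $O(1/d)$. Let $y_j\in L$ tend to a
point $z\in K$, and apply Lemma~\ref{th:blowup} with $\rho_j=d(y_j)$
and $z_j$ a point of $K$ nearest to $y_j$. Near $y_j$ the leaf
converges to part of a plane $\Pi$ orthogonal to $\ell$, and the
convergence continues along any path in $\Pi\setminus K_\infty$. Such a
path cannot reach $\ell$, so $\Pi\cap\ell$ belongs to $K_\infty$. It is
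then the point of $K_\infty$ nearest to $\lim y_j$, so it is the
origin. Thus the rescaled leaf contains graphs converging to the
universal cover of $\Pi\setminus\{0\}$, and the rescaled $d$ converges
on $\Pi$ to the distance from the origin.

For $y\in L$ close to $z$, follow the leaf once around the axis in each
direction, and let $\omega(y)$ be the distance from $y$ to the nearer
of the two sheets reached. Then $\omega(y)\leq d(y)$. If the
$\omega(y_j)$ are non-zero, consecutive sheets are disjoint. By the
Harnack inequality their normalised separation converges to a positive
harmonic function on the universal cover of $\Pi\setminus\{0\}$, and
this must be constant.

It follows that for all $y$ close enough to $z$, moving half way to the
axis gives a point $y'\in L$ with
\[ \dist(y,y')\leq0.6\,d(y),\qquad d(y')\leq0.6\,d(y),\qquad
   \omega(y')\geq0.9\,\omega(y). \]
The iterates stay close to $z$, and since $\omega\leq d$ we conclude
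that $\omega(y)=0$. So the sheets close up, and the nearly flat annuli
through $y,y',y'',\ldots$ fit together to form a punctured disc
$D\subset L$. We can take $D$ to contain $y$ and to have $d>d(y)$ on
its boundary circle. The closure of $D$ is stationary and has density
one at the puncture, so it is smooth there \cite{Al}.

Now suppose that a divergent path of finite length in $L$ tends to
$z\in K$. Let $y$ maximise $d$ on a short final segment of the path.
After $y$ the path cannot leave $D$, so it ends at the puncture.
\end{proof}

Isolated punctures do not affect stability. So the extended leaf has
locally bounded curvature in $M\setminus E$, and its closure there is a
minimal lamination with stable leaves. This contradicts ($*$) and
completes the proof of Theorem~\ref{th:iff}.

\end{document}
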